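# The theta correspondence as a Fourier transform, and the Adams conjecture for ABV-packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, on the Langlands dual side, the $p$-adic theta correspondence of type I is a partial Fourier transform followed by restriction to a slice. This holds for all irreducible representations and both Witt towers. We deduce that theta lifting preserves microlocal multiplicities whenever two standard $L$-functions have the same order of pole at one point. In particular, Hazeltine's Adams conjecture for ABV-packets holds outside an explicit finite set of ranks. For Arthur parameters the pole condition is also necessary, which gives a closed formula for the range of validity of the Adams conjecture. For general parameters we disprove several of Hazeltine's conjectures about the remaining ranks.

## 1. Introduction

Let $F$ be a $p$-adic field, and let $E$ be $F$ or a quadratic extension of $F$. Let $(G,H)$ be a symplectic–even orthogonal, metaplectic–odd orthogonal (in either order), or unitary dual pair. We use the splitting characters $\chi_V,\chi_W$ and the local Langlands correspondence as in [AG].

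Suppose the parameters of $H$ have dimension $\alpha\ge1$ more than those of $G$, and put $\beta=(\alpha-1)/2$. We write $\theta(\pi)$ for the theta lift of $\pi$ to either Witt tower. If $G$ is orthogonal, this means the lift of $\pi$ or of $\pi\otimes\det$. For an $L$-parameter $\phi$ of $G$, put
$$\phi_\alpha=\chi_W\chi_V^{-1}\phi\ \oplus\ \bigoplus_{i=-\beta}^{\beta}\chi_W|\cdot|^i .$$

An irreducible representation $\pi$ with infinitesimal parameter $\lambda$ corresponds to a simple $H_\lambda$-equivariant perverse sheaf $P(\pi)$ on the Vogan variety $V_\lambda$. Let $m_\phi(\pi)$ be the multiplicity, in the characteristic cycle of $P(\pi)$, of the conormal variety to the orbit of $\phi$. The ABV-packet is $\Pi^{\rm ABV}_\phi=\{\pi: m_\phi(\pi)\ne0\}$; see [Vo, CFMMX, CH+].

### Known results

Adams [Ad] conjectured that $\theta$ maps the Arthur packet of $\psi$ to that of $\chi_W\chi_V^{-1}\psi\oplus\chi_W\otimes S_1\otimes S_\alpha$. The following is known.

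- For symplectic–even orthogonal pairs, Mœglin [Mo] proved this for large $\alpha$, found counterexamples, and asked for the exact set of valid $\alpha$. Bakić and Hanzer [BH2] showed that this set is a half-line, found its endpoint by a recursive algorithm, and proved the conjecture on the going-up tower. Hazeltine [H1] studied the dependence on $\psi$.
- Chen [Ch] proved the conjecture for metaplectic groups and large $\alpha$.
- Atobe–Gan [AG] and Bakić–Hanzer [BH1] gave a combinatorial algorithm for the Langlands parameter of every theta lift.
- Arthur packets of non-metaplectic classical groups are ABV-packets, assuming a twisted Kazhdan–Lusztig hypothesis for $\mathrm{GL}_N$ [CH+].

Most representations lie in no Arthur packet. To make $\theta$ functorial for all representations, Hazeltine [H2] conjectured that $\theta(\Pi^{\rm ABV}_\phi)\subset\Pi^{\rm ABV}_{\phi_\alpha}$ for every $\phi$ and large $\alpha$, with refinements for small $\alpha$. He proved the analogue for general linear groups and large $\alpha$. For type I pairs he proved only the case $\phi=\phi_\pi$ on the going-down tower.

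### New results

The relevant factor of $V_\lambda$ consists of degree-one operators $x$ on a graded space $M$. For $H$, the space is $M\oplus L$, where $L$ has dimension one in each degree $-\beta,\dots,\beta$. Let $\mathfrak F$ be the Fourier transform in the components of $x$ lying between degrees $-\beta$ and $\beta$. Let $\iota(z)=z\oplus f$, where $f$ is a regular nilpotent of degree $-1$ on $L$. Details are in §§2–3.

**Theorem A.** *Let $\sigma$ be an irreducible representation of $H$, and let $r$ be the rank of its monodromy operator from degree $\beta$ to degree $\beta+1$. Then $\sigma$ is a theta lift from $G$ or a pure inner form of $G$ (up to $\det$, if $H$ is orthogonal) if and only if $\iota^*\mathfrak FP(\sigma)$ is nonzero on the rank $r$ locus. If $\sigma=\theta(\pi)$, then $\pi$ has the same rank $r$, and on that locus*
$$\iota^*\mathfrak F P(\theta(\pi))\cong\mathfrak FP(\pi),$$
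*up to a shift and a twist by a character of $\pi_0(H_\lambda)$.*

Let $p_s(\phi)$ be the order of the pole of $L(\,\cdot\,,\phi\otimes\chi_V^{-1})$ at $s$.

**Theorem B.** *Let $\phi$ and $\pi$ have the same infinitesimal parameter, and suppose $\theta(\pi)\neq0$. If $p_{(\alpha+1)/2}(\phi)=p_{(\alpha+1)/2}(\phi_\pi)$, then*
$$m_{\phi_\alpha}(\theta(\pi))=m_\phi(\pi).$$
*If $p_{(\alpha+1)/2}(\phi)=0$, which holds for all but finitely many $\alpha$, then $\Pi^{\rm ABV}_{\phi_\alpha}$ consists exactly of the nonzero theta lifts of members of $\Pi^{\rm ABV}_\phi$ (and their twists by $\det$, if $H$ is orthogonal).*

This proves parts (1) and (4) of [H2, Conjecture 3.7] for all the pairs above and both towers.

**Theorem C.** *Let $\phi=\phi_\psi$ be of Arthur type, let $\pi\in\Pi_\phi^{\rm ABV}$, and suppose $\theta(\pi)\ne0$. The following are equivalent:*

1. *$\theta(\pi)\in\Pi^{\rm ABV}_{\phi_\alpha}$;*
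2. *$p_s(\phi)=p_s(\phi_\pi)$ for $s=\frac{\alpha+1}2$;*
3. *$p_s(\phi)=p_s(\phi_\pi)$ for all $s\in\frac{\alpha+1}2+\mathbb Z_{\ge0}$.*

*They hold whenever the lift of $\pi$ to the going-up tower is nonzero at $\alpha$.*

For instance, in [H2, Example 3.14] the pole orders differ at $s=1,2$ and agree for $s\ge3$. This gives the threshold $\alpha=5$ recorded there.

Pole orders are monotone for the closure order. So Theorem C implies Conjectures 2.6 and 3.10 of [H2] for ABV-packets of Arthur type, and hence for Arthur's packets wherever [CH+] applies. The second conjecture was open for every type I pair. Theorem C itself does not use [CH+].

**Theorem D.** *Parts (2) and (3) of [H2, Conjecture 3.7], namely validity on the going-up tower and persistence in $\alpha$, are false. They fail for the split group $\mathrm O_{32}$ or $\mathrm O_{36}$. The Adams conjecture for ABV-packets of general linear groups [H2, Conjecture 4.4] fails for $(\mathrm{GL}_{n},\mathrm{GL}_{n+2})$ with $n=16$ or $18$.*

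Part (5) of [H2, Conjecture 3.7] follows from Theorems B and C when the smaller parameter is of Arthur type. We leave it open in general.

**Sources of ideas.** Relative Langlands duality predicts that the Weil representation is dual to a hook-type Slodowy slice [BZSV, GW], and this suggested the map $\iota$. Partial Fourier transforms and rank strata on quivers are used in [Lu, KS]. The induction in §4 imitates the mirabolic method of [BZ].

## 2. Preliminaries

### 2.1. Graded spaces

Put $I=\beta+\mathbb Z$ and $\kappa=(-1)^{2\beta}$. A *graded space* is a finite-dimensional complex space $M=\bigoplus_{i\in I}M_i$ with a nondegenerate $\kappa$-symmetric form pairing $M_i$ with $M_{-i}$. Let $G(M)$ be its group of graded isometries. Let $V(M)$ be the space of skew-adjoint operators of degree $1$. Its dual is the space of skew-adjoint operators of degree $-1$.

The Jordan strings of $x\in V(M)$ give a multiset $\mathfrak m$ of segments, stable under $[a,k]\mapsto[a,k]^\vee=[-k,-a]$. It determines the orbit $C_{\mathfrak m}$ of $x$. Call $[a,k]$ *positive*, *centred* or *negative* according to the sign of $a+k$. Write $[k]=[k,k]$, and let $\mu_k$ be the multiplicity of $[-k,k]$.

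The reductive quotient of the stabilizer of $x$ is a product of general linear groups and the groups $\mathrm O(\mu_k)$. So the simple equivariant perverse sheaves are the $P(\mathfrak m,\eta)$, where $\eta$ assigns a sign $\eta_k$ to each $k$ with $\mu_k>0$.

Let $p_e(\mathfrak m)$ be the number of segments beginning at $e$. Then
$$p_e(\mathfrak m)=\dim\ker(x|M_{-e})=\dim M_e-\operatorname{rank}(x|M_{e-1}).\tag{2.1}$$

Let $L$ be the graded space with basis $l_i$ $(|i|\le\beta)$ and skew-adjoint operator $f\colon l_i\mapsto l_{i-1}$. Put $\ell=\sum_{|i|\le\beta}[i]$.

### 2.2. Dictionary

Given $\lambda$, put $M_i=\mathrm{Hom}_{W_E}(\chi_V|\cdot|^i,\lambda)$. The pair $(H_\lambda,V_\lambda)$ is the product of $(G(M),V(M))$ and a complementary factor. For symplectic groups we harmlessly replace the dual group $\mathrm{SO}_N$ by $\mathrm O_N=\mathrm{SO}_N\times\{\pm1\}$.

If $\phi$ has multisegment $\mathfrak m$, then $p_e(\phi)=p_e(\mathfrak m)$ for $e\in I$, because the segment $[a,k]$ contributes $\zeta_E(s+k)$ to the $L$-function. The same construction for $\phi_\alpha$ and $\chi_W$ gives the space $M\oplus L$, the multisegment $\mathfrak m+\ell$, and the same complementary factor.

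For metaplectic groups, [H2] does not fix $P(\pi)$. We use the Gan–Savin parameter with the signs of the summands $1\otimes S_{2k}$ reversed. Such a correction is needed: the odd Weil representation of $\mathrm{Mp}_2$ is supercuspidal but has Gan–Savin parameter $(S_2,+)$.

### 2.3. The explicit theta correspondence

Given $(\mathfrak m,\eta)$, choose segments $\Delta_k=[a_k,k]$ for $k=\beta,\beta-1,\dots$ as follows. The segment $\Delta_k$ is the shortest positive segment of $\mathfrak m$ ending at $k$, subject to $a_k<a_{k+1}$ if $k<\beta$. Let $j\ge-\frac12$ be the first index for which there is no such segment. Call the chain *exceptional* if $0\le j<\beta$ and $a_{j+1}=-j$.

We say that $(\mathfrak m,\eta)$ *descends at level $\beta$* if the following hold.

- **(D1)** $\mu_k>0$ for $0\le k\le j$, and $\mu_k$ is odd for $0\le k<j$. If the chain is exceptional, $\mu_j$ is also odd.
- **(D2)** $\eta_k=-\eta_{k-1}$ for $1\le k\le j$. If $I\neq\mathbb Z$ and $j\ge\frac12$, then $\eta_{1/2}=-1$.

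In that case define $\mathfrak m^-$ by replacing each pair $\Delta_k,\Delta_k^\vee$ by $[a_k,k-1],[a_k,k-1]^\vee$, and deleting one copy of $[-j,j]$ if $j\ge0$. Put
$$\eta_k^-=\begin{cases}-\kappa\eta_k&\text{if }k<j,\text{ or if }k=j\text{ and the chain is exceptional},\\ \ \ \kappa\eta_k&\text{otherwise.}\end{cases}$$

**Theorem 2.1** (Atobe–Gan, Bakić–Hanzer). *Let $\sigma\in\mathrm{Irr}(H)$ have data $(\mathfrak m,\eta)$. It is a theta lift in the sense of Theorem A if and only if $(\mathfrak m,\eta)$ descends at level $\beta$. If $\sigma=\theta(\pi)$, then, up to a character of $\pi_0(H_\lambda)$, the representation $\pi$ has data $(\mathfrak m^-,\eta^-)$ and the same sheaf as $\sigma$ on the complementary factor.*

This restates [AG, Theorems 4.1, 4.3, 4.5] and [BH1, §§5–6]; see also [BH2, Appendix A]. There one shortens the chain and lifts the tempered part $\tau$ of $\sigma$ down by $2j+1$. In the exceptional case, the tempered part of $\pi$ is instead the one whose lift is the Langlands quotient $L(\delta[-j,j+1];\tau)$. It is read from [AG, Theorem 4.5].

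In [AG] the sign changes are written as root numbers. On our segments they are evaluated by $\varepsilon(S_a\otimes S_b)=(-1)^{\min(a,b)}$ for $a+b$ odd. On any other summand $\rho\otimes S_a$, the resulting sign is trivial for $a$ even and independent of $a$ for $a$ odd. It is therefore a character of $\pi_0(H_\lambda)$.

Such twists do not change characteristic cycles, and characteristic cycles are multiplicative in exterior products. We therefore ignore the complementary factor from now on.

The datum $(\mathfrak m+\ell,\kappa\eta)$ always descends to $(\mathfrak m,\eta)$. We call it the *split lift*. Define
$$\omega(\mathfrak m,\eta)=(-1)^{\mu_0}\ \text{ if }I=\mathbb Z,\qquad \omega(\mathfrak m,\eta)=\eta_{1/2}\ \text{ if }I\ne\mathbb Z,$$
with $\omega=0$ in the second case if $\mu_{1/2}=0$.

**Lemma 2.2.** *A split lift changes $\omega$ to $-\omega$. If $\beta\ge1$, $[\beta]\notin\mathfrak m$, and $(\mathfrak m,\eta)$ descends at level $\beta$, then $\omega=-1$.*

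*Proof.* The first claim is clear. Lengths do not decrease along the chain, so in the second claim no $\Delta_k$ is a singleton. If $I=\mathbb Z$, then either $j\ge1$, or $j=0$ and the chain is exceptional. In both cases $\mu_0$ is odd. If $I\neq\mathbb Z$, then $j\ge\frac12$ and (D2) applies. ∎

### 2.4. Fourier transforms

We regard perverse sheaves as regular holonomic $\mathcal D$-modules and keep sheaf notation. We often omit shifts. The Fourier transform along a vector bundle is the integral transform with kernel $e^{\langle\,,\rangle}$. We use the following standard facts [Br, HK, KL].

The transform is an equivalence on equivariant perverse objects. It can be computed one group of variables at a time, and it commutes with base change and with proper direct image along the base. It exchanges objects constant along a subbundle with objects supported on the annihilator.

On monodromic perverse sheaves it is the Fourier–Sato transform and preserves characteristic cycles. In that case the Euler characteristic of its stalk at $\xi$ is, up to the sign of the shift,
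$$\int_{\xi=0}\chi(\mathcal F)\,d\chi_c-\int_{\xi=1}\chi(\mathcal F)\,d\chi_c.\tag{2.2}$$
The trace of a finite-order linear symmetry fixing $\xi$ is given by the same formula, using local traces on its fixed subspace.

## 3. The operation $R$ and characteristic cycles

Write $V(M)=V_{\rm in}\oplus V_{\rm out}$, where $V_{\rm in}$ consists of the components $M_i\to M_{i+1}$ with $-\beta\le i<\beta$. Put $V^\beta(M)=V_{\rm in}^*\oplus V_{\rm out}$, and let $\mathfrak F$ be the Fourier transform along $V_{\rm in}$. Dilations of $V_{\rm in}$ are induced by $G(M)$, so equivariant sheaves are monodromic.

A point $z=(y,x)\in V^\beta(M)$ is a self-dual representation of a quiver of type A. It is an orthogonal sum of centred intervals and dual pairs of intervals, and there are finitely many orbits [DW].

The cotangent bundles of $V(M)$ and $V^\beta(M)$ are identified. In both descriptions, the union of the conormal bundles to the orbits is $\Lambda=\{(x,y):[x,y]=0\}$. So the closure $\Lambda_{\mathfrak m}$ of the conormal bundle to $C_{\mathfrak m}$ is also the conormal variety of a unique orbit $O_{\mathfrak m}\subset V^\beta(M)$. It projects onto $\overline{O}_{\mathfrak m}$. Write $m_{\mathfrak m}(P)$ for its multiplicity in the characteristic cycle of $P$.

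For $z\in V^\beta(M)$, put
$$K(z)=\ker(x\colon M_\beta\to M_{\beta+1}),\qquad Q_z(u,v)=\langle u,y^{2\beta}v\rangle\quad(u,v\in M_\beta).$$
The form $Q_z$ is symmetric. A subscript $r$ denotes the smooth locus where $x|M_\beta$ has rank $r$. Write $r(\mathfrak m)$, or $r(P)$ if $P=P(\mathfrak m,\eta)$, for this rank on $C_{\mathfrak m}$.

Let $M'=M\oplus L$ and $\iota(z)=z\oplus f$. The map $\iota$ is equivariant for $G(M)\times\{\pm1\}$, where $\pm1$ acts on $L$.

**Proposition 3.1.** *The map*
$$G(M')\times^{G(M)\times\{\pm1\}}V^\beta(M)_r\longrightarrow V^\beta(M')_r$$
*induced by $\iota$ is smooth, with image the open set $U=\{z':Q_{z'}|_{K(z')}\neq0\}$. The fibre over $z'\in U$ is irreducible and homogeneous under the stabilizer of $z'$. The resulting bijection of orbits sends $O_{\mathfrak m}$ to $O_{\mathfrak m+\ell}$ whenever $r(\mathfrak m)=r$.*

*Proof.* Let $z'=(y',x')$, and let $v\in K(z')$ be anisotropic. The space $L_v$ spanned by $v,y'v,\dots,y'^{2\beta}v$ is a nondegenerate subrepresentation isometric to $(L,f)$. The isometry is unique up to sign, and $L_v^\perp\cong M$. Hence the source of the map is the variety of pairs $(z',\mathbb Cv)$ with $v\in K(z')$ anisotropic. This is an open subset of a projective bundle over $V^\beta(M')_r$, which gives smoothness, the image and irreducibility.

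The isometry equal to $-1$ on $L_v$ and $1$ on $L_v^\perp$ fixes $z'$ and acts on $K(z')$ as the reflection in $v$. If $u,u'$ have the same nonzero norm, then one of $u\pm u'$ is anisotropic, and its reflection exchanges $\mathbb Cu$ and $\mathbb Cu'$. So the fibres are homogeneous.

For generic $(x,y)\in\Lambda_{\mathfrak m}$ we have $(x\oplus0,y\oplus f)\in\Lambda_{\mathfrak m+\ell}$. Thus $\iota(O_{\mathfrak m})\subset\overline O_{\mathfrak m+\ell}$, and so $O_{\mathfrak m+\ell}\subset U$.

Conversely, take a generic $(x',y')\in\Lambda_{\mathfrak m+\ell}$, with projection $z'$, and an anisotropic $v\in K(z')$. Since $x'$ commutes with $y'$, it kills $L_v$. After conjugation, $z'=\iota(z)$ and $x'=x\oplus0$ with $x\in C_{\mathfrak m}$. The compression $y$ of $y'$ to $M$ commutes with $x$, and $(x,y)$ projects to $z$. So $z\in\overline O_{\mathfrak m}$.

Each of the orbits $O_{\mathfrak m+\ell}$ and $G(M')\iota(O_{\mathfrak m})$ thus lies in the closure of the other, so they are equal. ∎

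Let $P'$ be a simple sheaf on $V(M')$, and put $r=r(P')$. By the proposition, $\iota^*\mathfrak FP'$ is, on the rank $r$ locus, zero or a shifted simple perverse sheaf. In the first case put $RP'=0$. In the second, there are a unique simple sheaf $RP'$ on $V(M)$ with $r(RP')=r$ and a unique character $\epsilon$ of $\{\pm1\}$ such that
$$\iota^*\mathfrak FP'\cong\mathfrak F(RP')\boxtimes\epsilon\quad\text{on }V^\beta(M)_r.$$

The pair $(RP',\epsilon)$ determines $P'$, because pullback along a smooth surjection with connected fibres is fully faithful on perverse sheaves. If a graded space does not contain $L$, we set $R=0$ on it, and Theorem A is read with this convention. We write $R_\beta$ when the level matters.

**Corollary 3.2.** *If $r(\mathfrak m)=r(P')$, then $m_{\mathfrak m+\ell}(P')=m_{\mathfrak m}(RP')$.*

*Proof.* Apply $\mathfrak F$ on both sides. On the open set where the rank is at least $r$, each sheaf is supported on the smooth closed rank $r$ locus. So the multiplicities can be computed on that locus. They are preserved by smooth pullback, and Proposition 3.1 matches the orbits. ∎

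## 4. Computation of $R$

**Theorem 4.1.** *If $(\mathfrak m,\eta)$ descends at level $\beta$, then $RP(\mathfrak m,\eta)=P(\mathfrak m^-,\eta^-)$. Otherwise $RP(\mathfrak m,\eta)=0$.*

Together with Theorem 2.1, this proves Theorem A. We compute $R$ one degree at a time. Each step reduces to a Fourier transform on a quadratic space.

### 4.1. Quadrics

Let $(D,q)$ be a nondegenerate quadratic space of dimension $n\ge2$, acted on by $\mathrm O(D)\times\mathbb G_m$. Apart from twists of the constant sheaf and of the skyscraper at $0$, the simple equivariant perverse sheaves are the following, for $\gamma=\pm1$.

- $\mathcal C(\gamma)$ is supported on the cone $q=0$. Reflections fixing a nonzero isotropic vector act on its stalk by $\gamma$. For $n=2$ there is no sign.
- $\mathcal K(\gamma)$ has full support. At an anisotropic $v$, reflections fixing $v$ act by $\gamma$, and $(s_v,-1)$ acts by $-\gamma$. Here $s_v$ is the reflection in $v$.

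**Lemma 4.2.** *If $n$ is even, the Fourier transform sends $\mathcal K(\gamma)$ to $\mathcal K(-\gamma)$, and sends $\mathcal C(\gamma)$ to a sheaf of type $\mathcal C$. If $n$ is odd, it exchanges $\mathcal C(\gamma)$ and $\mathcal K(-\gamma)$.*

*Proof.* The transform exchanges constant sheaves and skyscrapers, so it permutes the others. It preserves the action of $(-1,-1)$, which is $\gamma^n$ on $\mathcal C(\gamma)$ and $-\gamma^n$ on $\mathcal K(\gamma)$. Fix an anisotropic $\xi\in D^*$.

Let $n$ be odd. The projective quadric has the rational cohomology of a projective space, so $\mathcal C(\gamma)$ is constant on the cone. Formula (2.2) gives $1-\chi(S^{n-2})=1$. So the transform has full support, and the action of $(-1,-1)$ identifies it as $\mathcal K(-\gamma)$.

Let $n$ be even. The $\mathcal K(\pm1)$ are the only simple objects on which $(-1,-1)$ acts by $-1$. Hence they are extensions by zero from $\{q\neq0\}$, and the transform permutes them. In dimension $d$, formula (2.2) applied to the indicator function of $\{q\ne0\}$ gives $(-1)^d$. So a reflection fixing $\xi$ acts on the one-dimensional stalk of the transform by $\gamma(-1)^{n-1}/(-1)^n=-\gamma$. ∎

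### 4.2. Marked sheaves

For $0\le k\le\beta$, let $N^k=M\oplus\bigoplus_{|i|\le k}L_i$, and put
$$Y_k=\{(x,v):x\in V(N^k),\ 0\ne v\in N^k_k,\ xv=0\},\qquad X_k=\{x\in V(N^k):xl_k=0\}.$$
A *marked sheaf* is a simple $G(N^k)\times\mathbb G_m$-equivariant perverse sheaf on $Y_k$. For $k>0$, this is the same as a simple sheaf on $X_k$ equivariant for the stabilizer of the line $L_k$.

For fixed $x$, filter $K=\ker(x|N_k^k)$ by the spans $K^a$ of the ends of the strings $[a',k]$ with $a'\le a$. The stabilizer of $x$ acts on $K$ through all filtered automorphisms that are orthogonal on $K^{-k}/K^{-k-1}$. Indeed, its reductive part gives the action on the graded pieces. A map lowering the filtration extends to an $x$-linear map $u$ between the strings ending at $k$. It is then induced by $u-u^\dagger$, since the adjoint $u^\dagger$ kills $K$.

So an orbit in $Y_k$ is a multisegment with a *marked segment* $\Delta=[a,k]$, where $v\in K^a\setminus K^{a-1}$. A centred marked segment is *isotropic* or *anisotropic* according to the image of $v$ in $K^{-k}/K^{-k-1}$.

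A marked sheaf has signs attached to the remaining centred strings. In the anisotropic case it also has a *marked sign*: the action of $-1$ on the marked string combined with $-1\in\mathbb G_m$. Call a marked sheaf *dead* if its marked segment is negative or isotropic. The zero sheaf is also called dead.

Let $P'=P(\mathfrak m,\eta)$ and $r=r(P')$. Over the rank $r$ locus, $Y_\beta$ is a vector bundle minus its zero section. Let $\mathcal F_\beta$ be the intermediate extension of the pullback of $P'$ from that locus. Its marked segment is the shortest one ending at $\beta$; if there is none, $\mathcal F_\beta=0$. If that segment is centred, it is anisotropic with marked sign $\eta_\beta$.

For $k\ge1$ we have
$$X_k=V(N^{k-1})\times\mathrm{Hom}(N^{k-1}_{k-1},L_k),\qquad x=(\bar x,\xi).$$
The unipotent radical of the stabilizer of $L_k$ acts by $\xi\mapsto\xi+u\bar x$, for $u\in\mathrm{Hom}(N^{k-1}_k,L_k)$. So the Fourier transform of $\mathcal F_k$ in $\xi$ is supported on $\{(\bar x,v):\bar xv=0\}$. Its restriction to $v\ne0$ is a marked sheaf $\mathcal F_{k-1}$, or zero.

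We finish as follows. If $I=\mathbb Z$, let $\mathcal G$ be the restriction of $\mathcal F_0$ to $v=l_0$, a complex on $X_0=V(M)$. If $I\neq\mathbb Z$, the middle component of $x\in X_{1/2}$ is a symmetric form
$$\begin{pmatrix}b&\xi\\ \xi^t&t\end{pmatrix}\quad\text{on }M_{-1/2}\oplus L_{-1/2}.$$
Thus $x=(\bar x,\xi,t)$ with $\bar x\in V(M)$. Let $\mathcal G$ be the direct image with compact supports of $\mathcal F_{1/2}\otimes e^{t}$ on $V(M)$. Here we scale $t$ so that it is the pairing of $x$ with $f$.

**Claim.** On the rank $r$ locus, $\mathcal G\cong RP'$ up to shift.

To see this, restrict $\mathcal F_k$ to $v=l_k$ and extend it by zero from $X_k$ to $V(N^k)$. Apply $\mathfrak F$, always at level $\beta$, and restrict to the points $z\oplus f_k$, where $f_k$ is the compression of $f$ to degrees $[-k,k]$. Call the result $T_k$.

On the rank $r$ locus, $T_\beta=\iota^*\mathfrak FP'$, since $xl_\beta=0$ is a condition on $V_{\rm out}$. Performing the transform in $\xi$ first shows that $T_k=T_{k-1}$ up to shift. Finally, $T_0$ or $T_{1/2}$ is $\mathfrak F\mathcal G$. This proves the claim.

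### 4.3. One step

Let $k\ge1$, and let $(\bar x,\xi)$ lie in the open orbit of the support of $\mathcal F_k$, with marked segment $\Delta=[a,k]$. The multisegment of $\bar x$ is obtained by removing the end of the marked string and the beginning of its dual string. These are the same string exactly in the anisotropic case.

The sheaf $\mathcal F_k$ and its transform are simple and supported over the closure of the orbit of $\bar x$. So they are determined by their fibres over $\bar x$. The fibre of $\mathcal F_k$ is pulled back from $\bar K^*$, where $\bar K=\ker(\bar x|N^{k-1}_{k-1})$. On $\bar K$, the functional $\xi$ is the coordinate of the shortened marked string. There are three cases.

**(a) $\Delta$ is not anisotropic, and $a\ne-k+1$.** The shortened string is empty or not centred. The fibre is the constant sheaf on the annihilator of $\bar K^{a-1}$, twisted by the signs. Its transform is the constant sheaf on $\bar K^{a-1}$ with the same twist.

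So the new marked segment is the shortest one that ends at $k-1$ and begins before $a$. If there is none, $\mathcal F_{k-1}=0$. No sign changes. If the new marked segment is centred, it is anisotropic with marked sign $\eta_{k-1}$.

In the other two cases, the fibre is supported on the annihilator of $\bar K^{-k}$ and pulled back from the quadratic space $D=(\bar K^{-k+1}/\bar K^{-k})^*$. Its transform is supported on $\bar K^{-k+1}$ and is pulled back from the transform on $D$.

**(b) $\Delta=[-k+1,k]$.** The two shortened strings form a hyperbolic pair of centred strings. So $\dim D=\mu_{k-1}+2$, and the sheaf on $D$ is $\mathcal C(\eta_{k-1})$. By Lemma 4.2, $\mathcal F_{k-1}$ is dead unless $\mu_{k-1}$ is odd.

**(c) $\Delta$ is anisotropic, with marked sign $\gamma$.** Now $\dim D=\mu_{k-1}+1$ and $\xi$ is anisotropic. If $\mu_{k-1}=0$ or $\eta_{k-1}=\gamma$, the sheaf on $D$ is a twisted constant sheaf, and $\mathcal F_{k-1}$ is dead. Otherwise it is $\mathcal K(\eta_{k-1})$, and by Lemma 4.2, $\mathcal F_{k-1}$ is dead unless $\mu_{k-1}$ is odd.

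In the surviving cases of (b) and (c), the transform on $D$ is $\mathcal K(-\eta_{k-1})$. So the new marked segment is anisotropic with marked sign $\eta_{k-1}$, and the other copies of $[-k+1,k-1]$ carry the sign $-\eta_{k-1}$.

By (a), a dead sheaf stays dead. Outside case (b), a shortened dual of a positive segment is negative. So earlier steps create no new positive or centred candidates in (a).

Hence the marked segments first run through the chain $\Delta_\beta,\dots,\Delta_{j+1}$ of §2.3. If they survive, they then run through $[-k,k]$ for $k\le j$, with marked sign $\eta_k$. Survival to the last level is equivalent to (D1) together with the alternating condition in (D2). The signs reversed along the way are those with $k<j$, and also $k=j$ in the exceptional case.

### 4.4. The last step

Let $I=\mathbb Z$. If $\mathcal F_0$ is dead, it is supported on isotropic vectors $v$, so $\mathcal G=0$. Otherwise, restriction to $v=l_0$ deletes the marked segment $[0]$ and gives $P(\mathfrak m^-,\eta^-)$.

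Let $I\neq\mathbb Z$. The unipotent radical acts by
$$(\xi,t)\mapsto\bigl(\xi+bu,\ t+2\xi(u)+b(u,u)\bigr),\qquad u\in M_{-1/2}.$$
As before, $\mathcal F_{1/2}$ is determined by its fibre over a generic $\bar x$. If that fibre is constant in $t$, then so is $\mathcal F_{1/2}$, and $\mathcal G=0$. This happens if $\mathcal F_{1/2}$ is dead and nonzero, since then $\xi$ is nonzero on $\ker b$.

Otherwise the fibre is supported on the points $(bu,\ t'+b(u,u))$ with $u\in M_{-1/2}/\ker b$, and it is constant in $u$. In the variable $t'$ it is:

- the skyscraper at $0$, if the marked segment is $[\frac12]$;
- the Kummer sheaf of $\sqrt{t'}$, if the marked segment is centred with marked sign $-1$;
- constant, if the marked segment is centred with marked sign $+1$.

In the third case $\mathcal G=0$. This gives the remaining condition in (D2).

In the first two cases the integral of $e^{t'}$ against the sheaf is one-dimensional. So is the Gaussian integral of $e^{b(u,u)}$, and the orthogonal group of $M_{-1/2}/\ker b$ acts on it by the determinant. Each centred string contributes one line to this space. So the stalk of $\mathcal G$ at $\bar x$ is one-dimensional, and every sign is multiplied by $-1=\kappa$.

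By the claim, $\mathcal G$ is simple on the rank $r$ locus, so this stalk identifies $RP'$ as $P(\mathfrak m^-,\eta^-)$. This proves Theorem 4.1 and Theorem A. ∎

## 5. Proof of Theorem B

By (2.1), the pole condition says that $\phi$ and $\phi_\pi$ have the same rank $r$ on $M_\beta$. By Theorem A, $RP(\theta(\pi))=P(\pi)$ up to a twist, and $\theta(\pi)$ also has rank $r$. Corollary 3.2 gives the equality of multiplicities.

Now suppose $p_{\beta+1}(\phi)=0$. Then $r=\dim M_{\beta+1}$ is the largest possible rank. The orbit of $\phi$ lies in the support of the sheaf of every member of $\Pi_\phi^{\rm ABV}$. So every member has rank $r$, and the same holds for $\Pi^{\rm ABV}_{\phi_\alpha}$.

The first part now shows that nonzero lifts of members of $\Pi^{\rm ABV}_\phi$ lie in $\Pi^{\rm ABV}_{\phi_\alpha}$. Conversely, if $\sigma\in\Pi^{\rm ABV}_{\phi_\alpha}$, Corollary 3.2 shows that $RP(\sigma)$ has nonzero multiplicity at $\phi$. By Theorem A, $\sigma$ is the lift of a member of $\Pi_\phi^{\rm ABV}$, up to $\det$ if $H$ is orthogonal. ∎

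## 6. Proof of Theorem C

**Lemma 6.1.** *At any level, if $R^2P\neq0$, then $P$ is the split lift of $RP$.*

*Proof.* Let $\widetilde P$ be the split lift of $RP$. By Theorem 4.1, $R\widetilde P=RP$. It suffices to show that the characters $\epsilon$ attached to $P$ and $\widetilde P$ agree.

The open orbit in the support of $\mathfrak FP$ contains a point $z\oplus f\oplus f$. The sign changes on the two copies of $L$ are conjugate in its stabilizer. The second acts on the stalk by $\epsilon(-1)$, while the action of the first is determined by $RP$. So $RP$ determines $\epsilon$. The same argument applies to $\widetilde P$. ∎

For the next two statements, work at a level $e\in I$ with $e\ge1$. For $z\in V^e(M)$, put $\rho(z)=\dim y^{2e}K(z)$. For $P=P(\mathfrak m,\eta)$, let $\rho(P)$ be the value of $\rho$ on the open orbit in the support of $\mathfrak FP$. Write $p_e(P)=p_e(\mathfrak m)$.

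**Lemma 6.2.** *If $R_eP=0$, then $p_e(P)\ge\rho(P)$.*

*Proof.* Write $\mathfrak FP=\mathrm{IC}(O,\mathcal L)$ and fix $z\in O$. By hypothesis $Q_z$ vanishes on $K=K(z)$. So $W=\bigoplus_{i=0}^{2e}y^iK$ is isotropic. Let $G_W\subset G(M)$ be its stabilizer, and put
$$S=\{(y',x')\in V^e(M):\ y'W\subset W,\ x'W_e=0\}.$$
Let $S_0\subset V_{\rm in}^*$ be the annihilator of $\{x\in V_{\rm in}:xW=0\}$. It is spanned by skew-adjoint parts of rank-one maps with image in $W$. So its elements map $W^\perp$ into $W$, and $S_0\subset S$.

For $z'\in O\cap S$, comparison of dimensions shows that $W$ is the subspace generated by $K(z')$. Hence $O\cap S$ is a single $G_W$-orbit, and the stabilizer of $z$ lies in $G_W$.

If $u\in\operatorname{Lie}G(M)$ and $[u,z]\in S$, then $uK\subset K$, and by descending induction on degree $uW\subset W$. Thus $T_zO\cap S=T_z(O\cap S)$.

Every $(x,y)\in\Lambda$ lying over $z$ satisfies $xW=0$, since $x$ commutes with $y$ and kills $K$. So the conormal space to $O$ at $z$ annihilates $S_0$, which means $S_0\subset T_zO$. It follows that $O\cap S$ is open in the preimage of a $G_W$-orbit in $S/S_0$.

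The local system also descends to that orbit. To see this, decompose $z$ into intervals. The space $W$ lies in the intervals $[a,e]$, and none of these is centred because $Q_z|_K=0$. Passing to $W^\perp/W$ replaces each such interval and its dual by $[a,-e-1]$ and its dual, which may be empty. The centred summands are unchanged.

So $\pi_0\mathrm{Stab}(z)$ maps isomorphically onto the component group of the induced representation on $W^\perp/W$. This map factors through the component group of the stabilizer of $z+S_0$, which proves that the local system descends.

Therefore $\mathcal F=\mathrm{IC}(O\cap S,\mathcal L)$ is constant along $S_0$. Its inverse Fourier transform is supported on $\{x\in V(M):xW=0\}$.

The sheaf $\mathfrak FP$ is a constituent of the direct image of the sheaf induced by $\mathcal F$ under the proper map $G(M)\times^{G_W}S\to V^e(M)$. This operation commutes with the Fourier transform. So every $x$ in the support of $P$ kills a conjugate of $W$. By (2.1), $p_e(P)\ge\dim W_{-e}=\rho(P)$. ∎

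**Proposition 6.3.** *Let $t$ be the multiplicity of $[e]$ in $\mathfrak m$. If $p_e(P)<\rho(P)$, then $R_eP\ne0$ and $\omega(P)=(-1)^{t+1}$.*

*Proof.* Lemma 6.2 gives $R_eP\neq0$. We use induction on $t$. The case $t=0$ is Lemma 2.2.

Let $t>0$. The descent removes one copy of $[e]$, so it lowers $p_e$ by one. Since $\rho(z\oplus f)=\rho(z)+1$, it also lowers $\rho$ by one. By induction, $R_e^2P\ne0$ and $\omega(R_eP)=(-1)^t$. By Lemma 6.1, $P$ is the split lift of $R_eP$, so $\omega(P)=(-1)^{t+1}$. ∎

**Lemma 6.4.** *Let $\mathfrak a$ be the multisegment of an Arthur parameter, and suppose $m_{\mathfrak a}(P)\ne0$. If $p_{e+1}(P)=p_{e+1}(\mathfrak a)$, then $\rho(P)\ge p_e(\mathfrak a)$.*

*Proof.* The space $M$ is a sum of blocks $S_a\otimes S_b$. Let $x$ be the raising operator of the first $\mathrm{SL}_2$, and $y$ the lowering operator of the second. Then $(x,y)\in\Lambda_{\mathfrak a}$, so its projection $z\in V^e(M)$ lies in the support of $\mathfrak FP$.

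A block contributes to $\ker(x|M_{-e})$ exactly when $(b-a)/2\ge e$, and then it contributes a line. In that case the block also has a line in $\ker(x|M_e)$, which $y^{2e}$ maps onto the first line. So $\rho(z)=p_e(\mathfrak a)$.

By hypothesis and (2.1), $z$ lies in the same rank locus as the open orbit in the support of $\mathfrak FP$. On that locus $K$ is a vector bundle, so $\rho$ is lower semicontinuous. Hence $\rho(P)\ge\rho(z)$. ∎

*Proof of Theorem C.* Clearly (3) implies (2), and (2) implies (1) by Theorem B.

Suppose (3) fails. Let $P=P(\pi)$, and let $\mathfrak a$ be the multisegment of $\phi$. Since $C_{\mathfrak a}$ lies in the support of $P$, we have $p_s(P)\le p_s(\mathfrak a)$ for all $s\in I$. Let $e\ge\beta+1$ be the largest index where the inequality is strict.

Lemma 6.4 gives $p_e(P)<\rho(P)$. By Proposition 6.3,
$$R_eP\neq0\qquad\text{and}\qquad\omega(P)=(-1)^{t+1},$$
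where $t$ is the multiplicity of $[e]$ in the multisegment of $\pi$.

By Theorem A, $\pi$ is a lift from a group whose parameters have dimension $2e+1>\alpha$ less than those of $G$. The conservation relation [SZ] then shows that its going-up lift vanishes at $\alpha$. This proves the last assertion of the theorem.

By the tower property [Ku] and Theorem A, we also have $R_\beta P\ne0$. So by Lemma 6.1, $P'=P(\theta(\pi))$ is the split lift of $P$ at level $\beta$, up to a twist that does not affect $\omega$. Hence $\omega(P')=-\omega(P)$.

Suppose that (1) holds. Adding $\ell$ changes neither $p_e$, nor $p_{e+1}$, nor $t$, because $e>\beta$. So Lemma 6.4 and Proposition 6.3 apply equally to $P'$ and the Arthur multisegment $\mathfrak a+\ell$. They give $\omega(P')=(-1)^{t+1}=\omega(P)$, a contradiction. Thus (1) implies (3). ∎

## 7. Proof of Theorem D

We first work with Vogan varieties of general linear groups, that is, with graded spaces without a form. There the full Fourier transform of $\mathrm{IC}(C_{\mathfrak m})$ is the intersection complex of the dual orbit. Indeed, stabilizers are connected, so the transform permutes the orbits. The support of the transform contains the dual orbit, and a permutation of a finite poset that moves every element weakly upward is the identity.

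Put $\mathfrak u=[1]+[2]$ and
$$\mathfrak a=2\bigl([1,2]+[2,4]+[3]+[4,5]\bigr),$$
$$\mathfrak b=[1,2]+[2,3]+[3,4]+[4,5]+[1,4]+[2,5].$$
Let $n_i$ be the multiplicity of $\Lambda_{\mathfrak a+i\mathfrak u}$ in the characteristic cycle of $\mathrm{IC}(C_{\mathfrak b+i\mathfrak u})$. The Kashiwara–Saito example [KS, CFK] says that $n_0\neq0$.

We claim that $n_2=0$. An operator $y$ of degree $-1$ commuting with $x\in C_{\mathfrak b+2\mathfrak u}$ kills the string $[1,4]$, because that string is generated in the lowest degree. So $y$ is not injective in degree $3$. The same then holds on the whole support of the Fourier transform of $\mathrm{IC}(C_{\mathfrak b+2\mathfrak u})$.

On the other hand, $\Lambda_{\mathfrak a+2\mathfrak u}$ contains a point where $y$ is injective in degree $3$. To construct it, map the two strings $[2,4]$ onto the two strings $[1,2]$, and the two strings $[3]$ onto the two strings $[2]$. This proves the claim.

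Hence there is an $i\in\{0,1\}$ with $n_i\ne0$ and $n_{i+1}=0$.

**General linear groups.** Shift degrees by $-3/2$, so that $\mathfrak u$ becomes $[-\frac12]+[\frac12]$. Choose $\phi$ and $\pi$ for $\mathrm{GL}_{16+2i}$ whose contragredients have the shifted multisegments $\mathfrak a+i\mathfrak u$ and $\mathfrak b+i\mathfrak u$.

Contragredients preserve ABV-packets [H2], so $\pi\in\Pi_\phi^{\rm ABV}$. For $\alpha=2$, the theta lift takes the contragredient and adds $\mathfrak u$ [Mi]. Since $n_{i+1}=0$, we get $\theta(\pi)\notin\Pi^{\rm ABV}_{\phi_2}$.

**Type I.** Take $G$ to be the split group $\mathrm O_{32+4i}$, with $\chi_V=\chi_W=1$. Let $\phi$ and $\phi_\pi$ be given by the unshifted multisegments $\mathfrak a+i\mathfrak u$ and $\mathfrak b+i\mathfrak u$, together with their duals. Since $M_0=0$, the Vogan variety is the one considered above, and $\pi\in\Pi^{\rm ABV}_\phi$.

The datum of $\pi$ does not descend at level $0$. By the conservation relation, its lifts to both towers are nonzero for every odd $\alpha\ge1$. By Theorem 2.1 they are split lifts. For $\alpha=1$, both ranks on $M_0$ are zero, so Theorem B gives $\theta(\pi)\in\Pi^{\rm ABV}_{\phi_1}$.

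For $\alpha=5$ we have $\ell=\mathfrak u+[0]+\mathfrak u^\vee$. The sheaf $P(\theta(\pi))$ is supported on the linear subspace where $x$ vanishes in degree $0$, and there it equals $\mathrm{IC}(C_{\mathfrak b+(i+1)\mathfrak u})$. So $m_{\phi_5}(\theta(\pi))=n_{i+1}=0$.

The predicted inclusion therefore holds at $\alpha=1$ and fails at $\alpha=5$, although the lifts to both towers are nonzero. ∎
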